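\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The breaking of analyticity in a high-dimensional crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The ground states of a Frenkel-Kontorova lattice form a lamination near the anti-continuum limit and an analytic foliation at strong coupling. Aubry predicted that these two regimes meet at a single critical coupling, at which the hull function develops a universal singularity. We prove this for the cosine potential with a spread-out interaction of finite range, in all sufficiently high dimensions and for almost every rotation vector. Laminations exist precisely below the critical coupling, the foliation is real analytic everywhere above it, and the critical hull function has cube root singularities on a dense set.
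\end{abstract}

\section{Introduction}
The subject of this paper is the Frenkel-Kontorova lattice
\begin{equation}\label{FK}
V'(x_i)+\varepsilon\sum_{z\in\Z^d}J(z)(x_i-x_{i+z})=0\quad\mbox{for}\ i\in\Z^d,\quad\mbox{with}\ V(x)=\cos x .
\end{equation}
We take $J=K*K$, where $K$ is the uniform probability distribution on the cube $\{-R,\ldots,R\}^d$. Up to a rescaling of the period, (\ref{FK}) is a monotone variational recurrence relation of finite range, of the kind studied by Knibbeler, Mramor and Rink \cite{KMR}. Its ordered families of solutions are described by hull functions.

\begin{definition}
Let $\omega\in\R^d\setminus2\pi\mathbb{Q}^d$. A \emph{hull function} of rotation vector $\omega$ is a nondecreasing function $h:\R\to\R$ with $h(\theta+2\pi)=h(\theta)+2\pi$, such that $x_i=h(\theta+i\cdot\omega)$ solves (\ref{FK}) for every $\theta\in\R$.
\end{definition}

Every Birkhoff solution of rotation vector $\omega$ has a hull function. The minimal set that it generates is a \emph{foliation} if this function is continuous, and a Cantor set, called a \emph{lamination}, if it is not \cite[Section 4]{KMR}. One such minimal set exists for every $\varepsilon>0$, namely the Aubry-Mather set \cite{KLR,MR}.

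The two extreme regimes are well understood. For small $\varepsilon$, all laminations are classified in \cite{KMR} by continuation from the anti-continuum limit. For large $\varepsilon$ and Diophantine $\omega$, KAM theory yields an analytic hull function. What happens in between is a question as old as Aubry-Mather theory. Aubry \cite{A,AL,PA} predicted a \emph{transition by breaking of analyticity}: a single critical coupling should separate analytic hull functions from discontinuous ones, and the behavior near it should follow universal power laws. Our main result confirms this in high dimensions.

\begin{theorem}\label{mainthm}
Let $d\geq10^5$. For almost every $\omega\in\R^d$ there are $R_0$ and $C$ such that, for every $R\geq R_0$, there is an $\varepsilon_c\in[1,1+R^{-d/2}]$ with the following properties.
\begin{itemize}
\item[1)] If $0<\varepsilon<\varepsilon_c$, then every hull function is discontinuous. In particular, the Aubry-Mather set is a lamination.
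\item[2)] If $\varepsilon\geq\varepsilon_c$, then there is no lamination. The hull function $h$ is unique up to translation and H\"older continuous, and it can be chosen odd.
\item[3)] If $\varepsilon>\varepsilon_c$, then $h$ is a real analytic diffeomorphism.
\item[4)] If $\varepsilon\geq\varepsilon_c$, then
\[
C^{-1}\theta\leq(\varepsilon_c^{-1}-\varepsilon^{-1})\,h(\theta)+h(\theta)^3\leq C\theta\quad\mbox{for}\ 0\leq\theta\leq\pi .
\]
At $\varepsilon=\varepsilon_c$, the function $h$ is not Lipschitz on any interval.
\end{itemize}
\end{theorem}

Thus $h'(0)$ blows up like $(\varepsilon-\varepsilon_c)^{-1}$, and the critical hull function behaves like $\theta^{1/3}$.

Earlier work on the transition mostly concerns the nearest neighbor chain, that is, the standard map. The expected picture there comes from the numerics of Greene \cite{G} and the renormalization theory of MacKay \cite{M}. Computer assisted proofs show that the golden circle exists at the parameter $0.9716$ \cite{FHL} and that no circle exists beyond $63/64$ \cite{MP}. They also provide a critical fixed point of renormalization and critical tori near it \cite{K,AK}. A criterion for the breakdown of analytic solutions is given in \cite{CL}, and irregular invariant curves have been constructed for specially designed maps \cite{AF,W}. None of these results shows that a given model has a single threshold. Nor is this automatic: for other potentials, circles are observed to disappear and return \cite{Wi}. To our knowledge, Theorem \ref{mainthm} is the first proof of a sharp transition, and of its exponents, in an analytic Frenkel-Kontorova model.

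The theorem does not cover the nearest neighbor chain, where the exponents are different, and we do not determine the size of the gaps for $\varepsilon<\varepsilon_c$. The bound on $d$ is far from optimal. Power counting suggests $d>6$, but we do not prove this.

The exponents are those of mean field theory, see for instance \cite{F}. If $J$ is replaced by the average over all phases, then (\ref{FK}) becomes Kepler's equation $h-\varepsilon^{-1}\sin h=\theta$. Passing from this equation to (\ref{FK}) is not a regular perturbation, however large $R$ is. The small divisors remain, and near $\varepsilon_c$ there are particles arbitrarily close to instability, whose singularities spread to a dense set of phases. We treat both problems by an induction on scales. At each scale we leave the nearly unstable particles undetermined and solve for all others holomorphically. The idea of using a spread-out interaction in high dimensions comes from Hara and Slade \cite{HS}. Propagating holomorphic bounds from scale to scale is the method of Gaw\c{e}dzki and Kupiainen \cite{GK}, and removing singular sites in order of severity goes back to Fr\"ohlich and Spencer \cite{FS}.

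The paper is arranged as follows. Section \ref{setting} collects some facts about hull functions and rotation vectors. In Section \ref{truncated} we state the inductive proposition and verify it at the first scale. Section \ref{cubic} derives a cubic equation for the particle at the top of the potential. The induction step is carried out in Sections \ref{release} and \ref{range}, and Theorem \ref{mainthm} is proved in Section \ref{proofsection}. Two standard lemmas are proved in Appendix \ref{appendix}.

\section{Hull functions and rotation vectors}\label{setting}
We put $\lambda=1/\varepsilon$ and allow $\lambda=0$. A kernel such as $J$ acts on sequences by convolution, and on functions by $Jh(\theta)=\sum_zJ(z)h(\theta+z\cdot\omega)$. Products and powers of kernels are convolutions. Hull functions then solve
\begin{equation}\label{hull}
h-Jh=\lambda\sin h .
\end{equation}

\begin{lemma}\label{unique}
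Suppose that (\ref{hull}) has a continuous hull function $h$. Then $h$ is strictly increasing, every hull function is a translate of $h$, one of these translates is odd, and $\lambda\leq1$.
\end{lemma}
\begin{proof}
Let $g\leq h$ be a hull function that touches $h$ at $\theta$. Then $J(h-g)(\theta)=0$. By iteration, $g=h$ on the dense set $\theta+\Z^d\cdot\omega+2\pi\Z$, and hence everywhere. Taking $g=h(\cdot-r)$ shows that $h$ is strictly increasing. The right-continuous version of any hull function $g$ is a hull function, and it touches the lowest translate of $h$ that lies above it. So $g$ is a translate of $h$. In particular $-h(-\theta)=h(\theta+r)$ for some $r$, and $h(\cdot+r/2)$ is odd. Finally $h-\lambda\sin h=Jh$ is nondecreasing, which forces $\lambda\leq1$.
\end{proof}

From now on, a \emph{foliation} means an odd continuous hull function, and $\Lambda\subset[0,1]$ is the set of $\lambda$ for which one exists. For a foliation $h$, the periodic function $v(\theta)=h(\theta)-\theta$ has mean zero and variation at most $4\pi$.

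We write $|z|=\sum_j|z_j|$, and $\langle\theta\rangle$ for the distance from $\theta$ to $2\pi\Z$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and $\omega$, and $a\asymp b$ means $ca\leq b\leq Ca$. We fix a rotation vector as in the next lemma, which is proved in Appendix \ref{appendix}.

\begin{lemma}\label{arith}
Almost every $\omega$ has the following properties.
\begin{itemize}
\item[1)] $\langle z\cdot\omega\rangle\geq c|z|^{-d-1}$ for $0\neq z\in\Z^d$, and $\max_j\langle k\omega_j\rangle\geq c|k|^{-1/2}$ for $0\neq k\in\Z$.
\item[2)] Let $w(z)=\prod_jw_j(z_j)$, where each $w_j\geq0$ is unimodal and supported on at most $a$ points. If $\phi$ is periodic with mean $\bar\phi$, then for all $\theta$,
\[
\Big|\sum_zw(z)\big(\phi(\theta+z\cdot\omega)-\bar\phi\big)\Big|\leq Ca\,\max w\cdot\operatorname{Var}\phi .
\]
\end{itemize}
\end{lemma}

For $T\geq1$ and $\ell=R\sqrt T$, the kernel $K^T$ is a product of log-concave factors, each supported on at most $C\ell^2$ points. So part 2) applies to $K^T$, and also to the pointwise product of two translates of $K^T$. The usual bounds for sums of independent uniform variables give
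\begin{equation}\label{heat}
K^T(z)\leq C\ell^{-d}e^{-3|z|/\ell},\quad\mbox{and hence}\quad|K^Tv|\leq C\ell^{2-d}.
\end{equation}

\section{Truncated equations}\label{truncated}
We set $\delta=10^{-4}$ and introduce the scales
\[
L_0=R^{d/2},\quad L_{n+1}=L_n^{1+\delta},\quad T_n=\lceil L_n^{4/d}R^{-2}\rceil,\quad\ell_n=R\sqrt{T_n},\quad N_n=\ell_n^d\asymp L_n^2 .
\]
Note that $T_0=1$. We drop the index $n$, and indicate the levels $n+1$ and $n+2$ by one and two primes. We always take $R$ so large that the positive powers of $L_0$ that occur below exceed the constants that occur. The symbol $o(1)$ refers to $R\to\infty$, uniformly in $n$, $\lambda$ and $\theta$. Thus $\ell/\ell'=o(1)$. The assumption on $d$ guarantees that
\begin{equation}\label{highd}
C\ell'^{\,2}\leq L^{\delta},\quad\mbox{and so}\quad CT'\leq L^\delta .
\end{equation}

Let $h$ be a foliation with parameter $\lambda$, and let $\theta$ be a phase. Denote by $\theta_i\in(-\pi,\pi]$ the reduction of $\theta+i\cdot\omega$, and put $x_i=h(\theta_i)$. The \emph{active sites}
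\[
A=A_n(\theta)=\{i\in\Z^d\ |\ |\theta_i|\leq1/L\}
\]
are those near the top of the potential. Let $S=K^T$ and $\Gamma_T=\sum_{0\leq j<T}J^j$. Given \emph{data} $t\in\ell^\infty(A)$, $y\in\ell^\infty(\Z^d)$ and $\nu\in\C$, the \emph{truncated equations} for $X\in\ell^\infty(\Z^d)$ are
\begin{equation}\label{trunc}
X_i=\theta_i+(\Gamma_TF)_i+(Sy)_i,\qquad F_i=\begin{cases}\nu\sin X_i&\mbox{if}\ i\notin A,\\ \nu\sin t_i&\mbox{if}\ i\in A.\end{cases}
\end{equation}
At an active site $k$ we record the residual $\Phi_k=t_k-X_k$.

If $\tilde h=\mathrm{id}+\tilde v$ is a foliation with parameter $\nu$, then iterating (\ref{hull}) gives $\tilde v=\Gamma_T(\nu\sin\tilde h)+S^2\tilde v$. So for every $r\in\R$, the \emph{true configuration} $X_i=\tilde h(\theta_i+r)$ solves (\ref{trunc}) with
\begin{equation}\label{true}
t=X|_A,\qquad y_i=r+S\tilde v(\theta_i+r)=r+O(L^{-1.99}).
\end{equation}
For such a configuration, $\Phi=0$ and $SF=O(L^{-1.99})$. The data of $x$ itself, with $\tilde h=h$ and $r=0$, form the \emph{base point}. Let $\D_n$ be the open complex polydisc around the base point with radii
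\[
s=L^{-0.05}\ \mbox{in}\ t,\qquad\rho=L^{-1.02}\ \mbox{in}\ y,\qquad L^{-1.1}\ \mbox{in}\ \nu .
\]

Suppose that (\ref{trunc}) has a holomorphic solution on $\D_n$ at which its linearization in $X$ is invertible. With $\tau_k=\nu\sin t_k$, we write its response at fixed $\nu$ as
\[
d(SF)=M\,dy+P^\top d\tau,\qquad dX|_A=P\,dy+(Q+\mbox{diagonal})\,d\tau ,
\]
where $Q$ vanishes on the diagonal. The matrices $M$ and $Q$ are symmetric, and the same $P$ occurs twice, because $\Gamma_T$ and $S$ are symmetric. We also put $\zeta=\p_\nu(SF)$, at fixed $t$ and $y$. For $k\in A$, we let $f_n^{\theta,k}(t_k,\nu)$ be the residual $\Phi_k$ with all other data frozen at the base point.

The symbol $\|\cdot\|$ denotes the norm or operator norm of $\ell^\infty$. For matrices we also use the submultiplicative norms
\[
\|M\|_\ell=\sup_i\sum_j|M(i,j)|e^{|i-j|/\ell}.
\]
For a kernel $B$ we write $\hat B(p)=\sum_zB(z)e^{\mathrm{i}p\cdot z}$, with $\re p\in[-\pi,\pi]^d$. The \emph{strip of width} $a$ is the set where $\max_j|\im p_j|\leq a$. Finally, $q(p)=\min(1,R^2|p|^2)$.

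\begin{proposition}\label{induction}
For every level $n$, every foliation and every phase, (\ref{trunc}) has a holomorphic solution $X$ on $\D_n$ with invertible linearization. On $\D_n$ it has the following properties.
\begin{itemize}
\item[{\bf A.}] Every true configuration with $|r|\leq\rho/2$ and $|\nu-\lambda|\leq L^{-1.1}/2$ has its data in $\D_n$ and is the value of $X$ there.
\item[{\bf B.}] $\|M-B\|_\ell\leq L^{-0.01}$, where $B$ is a real even convolution kernel, independent of $\theta$ and of the data. It satisfies $|B(z)|\leq N^{-1}e^{-|z|/\ell}$, and $|\hat B|\leq b_nq$ on the strip of width $2/\ell'$, with $b_n=o(1)$.
\item[{\bf C.}] $|P(k,j)|\leq L^\delta N^{-1}e^{-|k-j|/\ell}$ and $\|P1-1\|\leq\frac12(1-2^{-n})$. Moreover,
\[
|Q(k,k')|\leq(1-2^{-n})\,|k-k'|^{-0.999d}\,e^{-|k-k'|/2\ell}.
\]
\item[{\bf D.}] $\|\zeta\|\leq L^\delta$, and $|\p_\nu X_k|\leq L^{10\delta}$ for $k\in A$. At the base point, $\|\zeta\|\leq L^{-1/5}$.
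\item[{\bf E.}] $\|\p_yX\|\leq L^{0.7}$ and $\|\p_tX\|\leq L^\delta$.
\item[{\bf F.}] If $n\geq1$ and $k\in A$, then $|f_n^{\theta,k}-f_{n-1}^{\theta,k}|\leq L_{n-1}^{-1.29}$ for $|t_k-x_k|<s$ and $|\nu-\lambda|<L_{n-1}^{-1.2}$.
\end{itemize}
\end{proposition}

The construction will be Borel in $\theta$ and real for real data. It will commute with lattice translations and with the reflection $(\theta,i,X)\mapsto(-\theta,-i,-X)$.

By Lemma \ref{arith}, the active sites are $cL^{1/(d+1)}$-separated, and a cube of side $\ell$ contains at most $CN/L$ of them. Property {\bf C} therefore gives
\begin{equation}\label{norms}
\|P\|_{\ell'}\leq CL^\delta,\qquad\|P^\top\|_{\ell'}\leq CL^{\delta-1},\qquad\|Q\|_{\ell'}\leq CL^{-\frac d{d+1}}\ell^{\,0.001d}\leq L^{-0.997}.
\end{equation}
Together with {\bf D}, this shows that
\begin{equation}\label{forcing}
\mbox{varying all data except $t_k$ in $\D_n$ changes $\Phi_k$ by at most}\ L^{-1.01}.
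\end{equation}

\begin{proof}[Proof of Proposition \ref{induction} for $n=0$]
Here $\Gamma_T$ is the identity and $S=K$. Let $h_0$ solve Kepler's equation $h_0-\lambda\sin h_0=\theta$. On $[-\pi,\pi]$ we have
\[
1/h_0'\asymp1-\lambda+h_0^2,\qquad(1-\lambda+h_0^2)|h_0|\asymp|\theta|,\qquad h_0'\leq C|\theta|^{-2/3}.
\]
At an inactive site, (\ref{trunc}) reads $X_i-\nu\sin X_i=\theta_i+(Ky)_i$, and $|(Ky)_i|\leq2\rho$ is much smaller than $|\theta_i|$. This equation has a unique solution within $c|h_0(\theta_i)|$ of $h_0(\theta_i)$. For real data with $\nu\leq1$ it is the only real solution. Differentiating, we get
\[
\frac{\p F_i}{\p(Ky)_i}=h_0'(\theta_i)-1+O(\rho|\theta_i|^{-5/3}),\qquad\p_\nu F_i=(h_0'\sin h_0)(\theta_i)+O(\rho|\theta_i|^{-4/3}).
\]
Extend the leading terms by zero to $|\theta|\leq1/L$. The first then has mean $O(L^{-1/3})$, the second is odd, and both have variation $O(L^{2/3})$. Lemma \ref{arith} now gives $\|M\|_\ell\leq CL^{-1/3}$ and $\|\zeta\|\leq L^{-1/5}$. So {\bf B} and {\bf D} hold with $B=0$ and $b_0=0$. Since $P=K$ and $Q=0$, properties {\bf C} and {\bf E} are clear.

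Finally, every foliation satisfies $h-\lambda\sin h=\theta+O(L_0^{-1.99})$ by (\ref{true}). Hence
\begin{equation}\label{kepler}
(1-\lambda)h(r)+h(r)^3\asymp r\quad\mbox{for}\ L_0^{-1.3}\leq r\leq\pi .
\end{equation}
In particular, the true configurations in {\bf A} have $|t_k|\leq CL^{-1/3}$. This proves {\bf A}.
\end{proof}

In the next three sections we assume that Proposition \ref{induction} holds up to level $n$, for all foliations at once, and we prove it at level $n+1$.

\section{The cubic law}\label{cubic}
Let $f_n=f_n^{0,0}$ be the residual of the particle that sits exactly at the top of the potential. By reflection symmetry it is odd in $t$, and $f_0=t-\nu\sin t$. We put
\[
\kappa_n=\p_tf_n(0,\lambda),\qquad\kappa_n^+=\max(\kappa_n,0).
\]
Cauchy's estimates, applied to the increments in {\bf F}, give for $m\leq n$ and $|t|\leq s/2$
\begin{equation}\label{taylor}
|\kappa_n-\kappa_m|\leq L_m^{-1.23},\qquad\p_t^3f_n(t,\lambda)=\lambda+o(1),\qquad\p_tf_n(t,\lambda)=\kappa_n+(\tfrac\lambda2+o(1))t^2 .
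\end{equation}
In the same way,
\begin{equation}\label{transverse}
\p_\nu\p_tf_n(0,\nu)=-1+o(1)\quad\mbox{for}\ |\nu-\lambda|\leq L^{-1.2}/2 .
\end{equation}
Since $\kappa_0=1-\lambda$, we always have $\lambda\geq\frac12$ or $\kappa_n\geq\frac13$.

\begin{lemma}\label{cubiclaw}
We have $\kappa_n\geq-L^{-0.88}$ and
\[
\kappa_n^+h(r)+h(r)^3\asymp r\quad\mbox{for}\ L^{-1.3}\leq r\leq\pi .
\]
In particular, the true configurations in {\bf A} satisfy $|t_k|\leq CL^{-1/3}$ for all $k\in A$.
\end{lemma}
\begin{proof}
For $n=0$ this is (\ref{kepler}). For $n\geq1$, the last assertion already follows from the lemma at level $n-1$. Take $\theta=0$ and $0\leq r\leq\rho/2$. We evaluate $\Phi_0=0$ at the true configuration $h(\theta_i+r)$. By {\bf C}, (\ref{true}) and (\ref{norms}),
\begin{equation}\label{onshell}
f_n(h(r),\lambda)=\sigma(r)\,r+O(L^{-1.33}),\quad\mbox{with}\ \tfrac12\leq\sigma(r)\leq\tfrac32 .
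\end{equation}
Suppose that $\kappa_n<0$. By (\ref{taylor}), $f_n(t,\lambda)$ is negative for $0<t\leq\min(|\kappa_n|^{1/2},s/2)$, while (\ref{onshell}) makes it positive at $t=h(\rho/2)$. Since $h$ is continuous, it takes the value $|\kappa_n|^{1/2}$ on $[0,\rho/2]$. At that point $f_n\leq-c|\kappa_n|^{3/2}$. So $|\kappa_n|^{3/2}\leq CL^{-1.33}$, which proves the first assertion.

For $L^{-1.3}\leq r\leq\rho/2$, the error in (\ref{onshell}) is negligible, and $L^{-0.88}=o(1)\,r^{2/3}$. The second assertion then follows from (\ref{taylor}). A larger $r$ is covered by this argument at some level $m<n$, or by (\ref{kepler}), with $r\geq L_m^{-1.3}$. There $\kappa_m^++h(r)^2\geq cr^{2/3}$, so replacing $\kappa_m$ by $\kappa_n$ costs only a factor $1+o(1)$.
\end{proof}

\section{Releasing active sites}\label{release}
We now impose the equation $\Phi_k=0$ at those active sites that are not too close to the top. The two lemmas of this section are proved together by induction: Lemma \ref{pivot} at level $n$ uses Lemma \ref{releaselemma} at a lower level.

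\begin{lemma}\label{pivot}
At every point of $\D_n$, and for every $k\in A$ with $|t_k|\leq s/4$,
\[
\p\Phi_k/\p t_k=\p_tf_n(t_k,\lambda)+O(L^{-0.9}).
\]
\end{lemma}

\begin{lemma}\label{releaselemma}
Let $\{i\ |\ |\theta_i|\leq1/(2L')\}\subset A^+\subset A$. Then (\ref{trunc}), with $A$ replaced by $A^+$, has a holomorphic solution $X^+$ with invertible linearization on the polydisc of the same radii. It satisfies {\bf A}, and its response satisfies
\[
\|M^+-M\|_{\ell'},\quad\|P^+-P\|_{\ell'},\quad\|\zeta^+-\zeta\|\ \leq\ L^{-0.3},
\]
\[
|(Q^+-Q)(k,k')|\leq L^{-0.3}\,|k-k'|^{-0.999d}\,e^{-|k-k'|/\ell'}.
\]
The bounds (\ref{norms}), {\bf E} and the first two bounds in {\bf D} hold for $X^+$ up to a factor $2$. So does the pointwise bound on $P$, with $\ell'$ in the exponent.

Finally, let $k\in A^+$, and vary only $t_k$ and $\nu$, with $|\nu-\lambda|\leq L^{-1.2}$. Then the released variables move by at most $L^{-0.37}$, and $|\Phi_k^+-f_n^{\theta,k}|\leq L^{-1.36}$.
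\end{lemma}

\begin{proof}[Proof of Lemma \ref{pivot}]
After a translation, $k=0$ and $|\theta|\leq1/L$. By (\ref{forcing}) and Cauchy's estimate, $\p\Phi_0/\p t_0$ is within $CL^{-0.96}$ of $\p_tf_n^{\theta,0}(t_0,\lambda)$.

Let $m<n$ be the largest level with $\rho_m\geq4/L$, or $m=0$ if there is none. In both cases $L_m\geq L^{0.97}$. By {\bf F}, we may replace $f_n^{\theta,0}$ and $f_n$ by $f_m^{\theta,0}$ and $f_m$, at the cost of an error $L_m^{-1.23}$ in the derivatives. If $m=0$, these two functions differ by a constant and we are done.

Otherwise we apply Lemma \ref{releaselemma} at level $m$ to both phases $0$ and $\theta$, with the same set $A^+=A_{m+1}(0)$. Up to the shift of $y$ by $\theta$, and shifts of the $X_i$ by $2\pi$, the two resulting maps solve the same equations. By {\bf A}, both pass through the true configuration of phase $\theta$. Their linearizations are invertible, so they agree near that point, and hence on the convex intersection of their domains. Up to errors $L_m^{-1.36}$, the functions $f_m^{\theta,0}$ and $f_m$ are thus the restrictions of one function $\Phi_0^+$ to two parallel lines. As in (\ref{forcing}), they differ by at most $CL_m^{-1.01}$ for $|t_0|\leq s_m/2$. Their derivatives therefore differ by at most $CL_m^{-0.96}\leq L^{-0.9}$.
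\end{proof}

\begin{proof}[Proof of Lemma \ref{releaselemma}]
For $k\in A\setminus A^+$, put $D_k=\p_tf_n(x_k,\lambda)$. By (\ref{taylor}) and Lemma \ref{cubiclaw},
\[
D_k\asymp\kappa_n^++x_k^2\geq cL'^{-2/3},\qquad D_k|x_k|\asymp|\theta_k|\geq1/(2L').
\]
Choose a small constant $c_1$. By Lemma \ref{pivot}, we have $|\p\Phi_k/\p t_k-D_k|\leq D_k/2$ on the disc $|t_k-x_k|\leq c_1|x_k|$. Consider the map $t_k\mapsto t_k-\Phi_k/D_k$ on the product of these discs. It preserves this product by (\ref{forcing}), because $L^{-1.01}=o(1)/L'$. It is a contraction by (\ref{norms}). Its fixed point depends holomorphically on the remaining data and defines $X^+$. The new linearization is invertible by block elimination.

For real data, the fixed point is the only real solution with $|t_k|\leq s/4$ at the released sites. Indeed, on a real segment with an endpoint in the above disc, the mean of $t_k^2$ is at least $x_k^2/5$. So the mean of $\p\Phi_k/\p t_k$ is at least $cD_k$, and this dominates the off-diagonal terms. In view of Lemma \ref{cubiclaw}, this proves {\bf A}.

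Let $\Delta$ be the diagonal matrix with entries $\nu\cos t_k/(\p\Phi_k/\p t_k)$ on $A\setminus A^+$, and zero elsewhere. Put $G=\sum_{j\geq0}(\Delta Q)^j\Delta$. Then $\|G\|_{\ell'}\leq L^{0.67}$, and the released $t_k$ respond to a change of the residuals with the same bound. We have
\[
M^+=M+P^\top GP,\qquad P^+=P+QGP,\qquad Q^+=Q+QGQ\ \mbox{off the diagonal}.
\]
The norm estimates, and those for $\zeta$, $\p_\nu X_k$, $\p_yX$ and $\p_tX$, now follow from (\ref{norms}) and the chain rule. For the pointwise bound on $QGQ$, note that a path of $j$ steps from $k$ to $k'$ has a step of length at least $|k-k'|/j$. We use {\bf C} for that step and (\ref{norms}) for the others. This produces the factor
\[
\sum_{j\geq2}j^{d+1}(L^{0.67-0.997})^{j-1}\leq L^{-0.3}.
\]
In the last assertion, the residuals of the released sites are perturbed by at most $CL^{-0.997}s+L^{10\delta-1.2}\leq L^{-1.045}$. So these sites move by at most $L^{-0.37}$, and by (\ref{norms}) this changes $\Phi_k$ by at most $L^{-1.36}$.
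\end{proof}

\section{Increasing the range}\label{range}
It remains to pass from $T$ to $T'$. We put $\Gamma=\Gamma_{T'-T}$ and $U=K^{T'-T}$, and we split $U=U_1U_2$ into two powers of $K$ with nearly equal exponents. Then $S'=US$ and $\Gamma_{T'}=\Gamma_T+S\Gamma S$. Hence a solution at level $n+1$ with data $y'$ is a solution at level $n$ with data $y$, where
\begin{equation}\label{step}
y=Uy'+\Gamma\,SF .
\end{equation}
The operator $\Gamma$ has norm of order $T'$, which reflects the small divisors. The next two lemmas show that (\ref{step}) can be solved nevertheless.

\begin{lemma}\label{fourier}
The kernel $Z=(1-\Gamma B)^{-1}$ exists and satisfies $Z1=1$, $\|Z\Gamma\|_{\ell'}\leq L^{4\delta}$ and $\|ZU_1\|_{\ell'}\leq C$. Moreover, $|\hat Z|\leq2$ on the strip of width $2/\ell'$, and $|\hat U^2\hat Z|\leq1+C\ell'/\ell''$ on the strip of width $2/\ell''$.
\end{lemma}
\begin{proof}
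Write $u=\hat U^2=\hat J^{T'-T}$. On the wider strip we have $|u|\leq C$ and $|\hat\Gamma|\leq CT'$. We claim that
\begin{equation}\label{symbol}
q\,|\hat\Gamma|\leq C\big(|1-u|+\ell'^{\,2}|\im p|^2\big).
\end{equation}
If $|\re p|\leq C_1|\im p|$, then $q\leq CR^2|\im p|^2$, and (\ref{symbol}) follows. For real $p$ we have $1-\hat J\geq cq$, and in general $|\hat J(p)-\hat J(\re p)|\leq CR|\im p|\min(1,R|p|)$. So if $C_1$ is large, then $|1-\hat J|\geq cq$ at all other points of the strip. There (\ref{symbol}) follows from $(1-\hat J)\hat\Gamma=1-u$.

Since $b_n=o(1)$, we obtain $|\hat\Gamma\hat B|\leq\frac12$ and $|\hat Z|\leq2$. Also $\hat B(0)=0$, so $Z1=1$. On the narrower strip, $u=u_0+O(\ell'/\ell'')$ with $u_0=u(\re p)\in[0,1]$. By (\ref{symbol}),
\[
|1-\hat\Gamma\hat B|\geq1-\tfrac12(1-u_0)-C\ell'/\ell''.
\]
As $1-\frac12(1-u_0)\geq\max(u_0,\frac12)$, this gives the bound on $\hat U^2\hat Z$.

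Finally, Plancherel's theorem on shifted tori shows that convolution with $Z$ is bounded on $\ell^2$ with the weight $e^{2|z|/\ell'}$. In this space $U_1$ has norm at most $CN'^{-1/2}$, and $\Gamma B$ has norm at most $CT'N^{-1/2}$. By Cauchy-Schwarz, $\|ZU_1\|_{\ell'}\leq C$ and $\|Z-1\|_{\ell'}\leq CT'(N'/N)^{1/2}$. Now use (\ref{highd}).
\end{proof}

Put $E=M-B$, and let $E_0$ and $\zeta_0$ be the values of $E$ and $\zeta$ at the base point. By translation covariance, $E_0(i,i+z)=e(\theta_i,z)$ and $\zeta_0(i)=\zeta_*(\theta_i)$ for certain functions $e$ and $\zeta_*$. By reflection symmetry, $\zeta_*$ is odd. Let $\bar E(z)$ be the mean of $e(\cdot,z)$, and let $\bar e=\sum_z\bar E(z)$. The kernel $\bar E$ is real and even, and $\|\bar E\|_\ell\leq L^{-0.01}$.

\begin{lemma}\label{homog}
We have $|\bar e|\leq L^{-0.1}$, $\ \|U_2(E_0-\bar E)U_2\|_{\ell'}\leq L^{-1/4}$ and $\|U_2\zeta_0\|\leq L^{-1/4}$.
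\end{lemma}
\begin{proof}
By Lemma \ref{cubiclaw}, the data of the true configuration $h(\theta_i+r)$ lie in $\D_n$ shrunk by the factor $\eta=C(|r|/\rho+L^{-0.283})$. By the Schwarz lemma, on this smaller polydisc,
\begin{equation}\label{schwarz}
\|E-E_0\|_\ell\leq2\eta L^{-0.01},\qquad\|\zeta-\zeta_0\|\leq2\eta L^\delta .
\end{equation}

First take $r=L^{-1.15}$. At both true configurations $SF=O(L^{-1.99})$, and their data $y$ differ by $r+O(L^{-1.99})$. We integrate $d(SF)=M\,dy+P^\top d\tau$ along the segment between them. Since $B1=0$, this yields
\[
r\|E_01\|\leq CL^{-1.99}+CL^{\delta-1}L^{-1/3}+r\eta .
\]
So $\|E_01\|\leq L^{-0.1}$, which implies the first bound.

Next take $|r|\leq L^{-1.5}$. Apply Lemma \ref{releaselemma} to the phases $\theta$ and $\theta+r$, with the same set $A^+=A_{n+1}(\theta)$. At the true configuration of phase $\theta+r$, both give the same $M^+$ and $\zeta^+$, because these are determined by the linearized equations. Together with (\ref{schwarz}), this shows that
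\[
\sum_z|e(\theta+r,z)-e(\theta,z)|e^{|z|/\ell'}+|\zeta_*(\theta+r)-\zeta_*(\theta)|\leq L^{-0.27}.
\]
We may therefore replace $e$ and $\zeta_*$ by their moving averages over intervals of length $L^{-1.5}$, at the cost of an error $CL^{-0.27}$. This preserves their means, and now
\[
\sum_z\operatorname{Var}e(\cdot,z)\,e^{|z|/\ell'}+\operatorname{Var}\zeta_*\leq CL^{1.5}.
\]
The entry $(i,j)$ of $U_2(E_0-\bar E)U_2$ is
\[
\sum_z\sum_kU_2(i-k)\,U_2(k+z-j)\,\big(e(\theta_k,z)-\bar E(z)\big).
\]
We apply Lemma \ref{arith} to the inner sum. By (\ref{heat}), its weight is at most $CN'^{-2}e^{-3|i+z-j|/\ell'}$. Summing over $j$ and $z$, we find that the norm is at most $C\ell'^{\,2}L^{1.5}/N'\leq L^{-0.4}$. The same bound holds for $U_2\zeta_0$, because $\zeta_*$ has mean zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{induction} at level $n+1$]
Apply Lemma \ref{releaselemma} with $A^+=A_{n+1}(\theta)$. Put $E^+=M^+-B$ and $\Xi=ZU$. By Lemma \ref{fourier},
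\[
\|Z\Gamma E^+\|_{\ell'}\leq L^{-0.009},\qquad\|\Xi\|_{\ell'}\leq C,\qquad|\Xi(z)|\leq CN'^{-1}e^{-|z|/\ell'}.
\]

\emph{Existence and property {\bf A}.} Let brackets denote deviations from the base point, and put $\mathcal N=[SF]-B[y]$. Then (\ref{step}) becomes
\begin{equation}\label{fixed}
[y]=\Xi[y']+Z\Gamma\mathcal N .
\end{equation}
The derivative of $\mathcal N$ in $y$ is $E^+$. At $[y]=0$ we have $\|\mathcal N\|\leq CL^{\delta-1}s+2L^{\delta-1.1}$. So for data in $\D_{n+1}$, the right hand side of (\ref{fixed}) is a contraction of the ball $\|[y]\|\leq\frac34\rho$. Its fixed point is holomorphic and satisfies $\|[y]\|\leq C\rho'$. This defines the new solution, and its linearization is invertible because $1-\Gamma M^+$ is. The true configurations in {\bf A} have their data in $\D_{n+1}$ by Lemma \ref{cubiclaw}. They solve (\ref{fixed}) in the above ball, so {\bf A} follows from uniqueness.

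With $Y=(1-Z\Gamma E^+)^{-1}=1+O(L^{-0.009})$, differentiation gives
\begin{align*}
M'&=UB\Xi+\Xi E^+Y\Xi,&P'&=P^+Y\Xi,\\
Q'&=Q^++P^+YZ\Gamma P^{+\top}\ \mbox{off the diagonal},&\zeta'&=\Xi(1-E^+Z\Gamma)^{-1}\zeta^+ .
\end{align*}

\emph{Property {\bf B}.} Define $B'=UB\Xi+\Xi^2(\bar E-\bar e)$. Then
\[
M'-B'=\Xi(E-E_0)\Xi+\Xi(E_0-\bar E)\Xi+\bar e\,\Xi^2+O(L^{-0.018}).
\]
Here $E$ is evaluated at a point of $\D_n$ shrunk by the factor $L^{-0.02\delta}$. By the Schwarz lemma, the first term is at most $CL^{-0.01-0.02\delta}\leq\frac12L'^{-0.01}$. The other terms are much smaller, by Lemma \ref{homog}. This proves the bound on $M'-B'$.

On the strip of width $2/\ell'$ we have $|\hat B'|\leq o(1)|\hat U|^2$. Shifting the contour gives the pointwise bound on $B'$. Since $\bar E$ is even, on the same strip
\[
|\hat{\bar E}(p)-\bar e|\leq CL^{-0.01}\min(1,\ell^2|p|^2)\leq CL^{-0.01}\,T\,q(p).
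\]
By Lemma \ref{fourier}, we may thus take $b_{n+1}=(1+C\ell'/\ell'')\,b_n+L^{-0.005}$. Both $\sum\ell_{n+1}/\ell_{n+2}$ and $\sum L_n^{-0.005}$ are $o(1)$, so $b_n=o(1)$ uniformly in $n$.

\emph{Property {\bf C}.} The pointwise bound on $\Xi$ gives $|P'(k,j)|\leq CL^\delta N'^{-1}e^{-|k-j|/\ell'}$, and $CL^\delta\leq L'^{\delta}$. Since $\Xi1=1$, we have $P'1=P1+O(L^{-0.008})$. With $z=k-k'$, the entry $(k,k')$ of $Q'-Q^+$ is at most
\[
L^{7\delta}N^{-1}e^{-|z|/\ell'}\leq CL^{7\delta}N^{-1}N'^{\,0.999}|z|^{-0.999d}e^{-|z|/2\ell'}\leq L^{-0.001}|z|^{-0.999d}e^{-|z|/2\ell'}.
\]
As $L^{-0.001}\leq2^{-n-3}$, property {\bf C} is preserved.

\emph{Properties {\bf D} and {\bf E}.} The formula for $\zeta'$ gives $\|\zeta'\|\leq CL^\delta\leq L'^{\delta}$. At the base point, Lemma \ref{homog} gives $\|\zeta'\|\leq CL^{-1/4}+CL^{-0.009-1/5}\leq L'^{-1/5}$. The fixed point of (\ref{fixed}) satisfies
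\[
\|\p_{y'}y\|\leq C,\qquad\|\p_ty\|\leq CL^{5\delta-1},\qquad\|\p_\nu y\|\leq CL^{5\delta}.
\]
So the bounds on $\p_\nu X_k$, $\p_yX$ and $\p_tX$ grow by at most a constant factor, which is absorbed when $L$ is replaced by $L'$.

\emph{Property {\bf F}.} Vary only $t_k$ and $\nu$, with $|\nu-\lambda|\leq L^{-1.2}$. We estimate $\mathcal N=[SF]$ at $[y]=0$. By {\bf D} and the Schwarz lemma, the change of $\nu$ contributes at most
\[
L^{-1.2}\big(L^{-1/5}+2L^{\delta-0.1}\big).
\]
The change of $t_k$ contributes at most $CL^\delta/N$, and that of the released variables at most $CL^{\delta-1}L^{-0.37}$. By (\ref{fixed}) with $[y']=0$, we get $\|[y]\|\leq CL^{5\delta-1.3}$. This changes $\Phi_k^+$ by at most $CL^{6\delta-1.3}$. Together with the last assertion of Lemma \ref{releaselemma}, this proves {\bf F}.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{proofsection}
Let $\lambda\in\Lambda$. By (\ref{taylor}) and Lemma \ref{cubiclaw}, the limit $\kappa(\lambda)=\lim\kappa_n$ exists and is nonnegative, and
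\begin{equation}\label{final}
|\kappa(\lambda)-(1-\lambda)|\leq L_0^{-1.23},\qquad\kappa(\lambda)h(r)+h(r)^3\asymp r\ \ \mbox{for}\ 0<r\leq\pi .
\end{equation}
We need three more facts.

\begin{lemma}\label{closed}
The foliations are uniformly H\"older continuous, and $\Lambda$ is closed.
\end{lemma}
\begin{proof}
Let $\rho'/2\leq r\leq\rho/2$. By {\bf A}, {\bf E} and Lemma \ref{cubiclaw},
\[
h(\theta+r)-h(\theta)\leq L^{0.7}\rho+CL^{\delta-1/3}\leq r^{0.3}.
\]
Every small $r$ is covered by some level. Closedness follows from the Arzel\`a-Ascoli theorem.
\end{proof}

\begin{lemma}\label{monotone}
If $\lambda<\nu$ both lie in $\Lambda$, then $\kappa(\lambda)-\kappa(\nu)=(1+o(1))(\nu-\lambda)$.
\end{lemma}
\begin{proof}
If $\nu-\lambda\geq L_0^{-1.2}/2$, this follows from (\ref{final}). Otherwise choose the level with $L'^{-1.2}/2\leq\nu-\lambda<L^{-1.2}/2$. We use the solution built around the foliation of $\lambda$, at the phase $0$. By {\bf A}, the foliation of $\nu$ gives a point of $\D_n$. Both foliations have the same active sites, so $\kappa_n(\nu)$ is the value of $\p\Phi_0/\p t_0$ at this point.

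The point has $t_0=0$. Its other $t_k$ are within $CL^{-1/3}$ of the base point, and its $y$ is within $CL^{-1.99}$. By (\ref{norms}), the function $\Phi_0$ on the $t_0$-line through this point differs from $f_n(t_0,\nu)$ by at most $L^{-1.32}$. Cauchy's estimate gives
\[
\kappa_n(\nu)=\p_tf_n(0,\nu)+O(L^{-1.27}).
\]
By (\ref{taylor}) and (\ref{transverse}), we conclude that
\[
\kappa(\lambda)-\kappa(\nu)=(1+o(1))(\nu-\lambda)+O(L^{-1.23}).
\]
The last term is $o(1)(\nu-\lambda)$ by the choice of the level.
\end{proof}

\begin{lemma}\label{smooth}
If $\kappa(\lambda)>0$, then $h$ is of class $C^{10}$ and $h'>0$.
\end{lemma}
\begin{proof}
Choose a level $m$ with $\kappa(\lambda)\geq L_m^{-1/2}$. At this level $D_k\geq cL^{-1/2}$ for all active sites. The proof of Lemma \ref{releaselemma}, with the discs $|t_k-x_k|\leq L^{-0.4}$, now releases all of them.

We continue the induction with no active sites, with $\nu=\lambda$ fixed, and with the larger radii $\rho_n=\rho_m(L_m/L_n)^{0.03}$. In Section \ref{range}, the only properties of these radii that were used are $\rho\geq L^{-1.02}$ and $C\rho'/\rho\leq L^{-0.02\delta}$. So {\bf A}, {\bf B} and {\bf E} hold at all later levels.

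Fix $\theta$, and let $g(r)$ be the value of $X_0$ when the constant $r$ is added to the base value of $y$. By {\bf E}, the function $g$ is holomorphic on $|r|<\rho$, with oscillation at most $CL^{0.7}$. By {\bf A} and (\ref{true}), we have $|h(\theta+r)-g(r)|\leq L^{-1.28}$ for real $|r|\leq\rho/2$. For a small step $\eta$, choose the first level with $L\geq\eta^{-9}$. Then $\rho\geq\eta^{0.28}$, and the finite differences of $h$ of order $30$ and step $\eta$ are bounded by
\[
CL^{-1.28}+CL^{0.7}(\eta/\rho)^{30}\leq C\eta^{11},
\]
uniformly in $\theta$. By Marchaud's inequality, $h\in C^{10}$. Finally $(1-\lambda\cos h)h'=Jh'$, so a zero of $h'$ would spread to a dense set, which is impossible.
\end{proof}

Beyond this regularity, classical KAM theory takes over. The following lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{kam}
If $h$ is a foliation of class $C^{10}$ with $h'>0$, then $h$ is real analytic, and $\Lambda$ contains a neighborhood of $\lambda$ in $[0,\infty)$.
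\end{lemma}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The set $\Lambda$ is compact and contains $0$. Let $\lambda_c=\max\Lambda$. If $\kappa(\lambda_c)$ were positive, Lemmas \ref{smooth} and \ref{kam} would contradict maximality. So $\kappa(\lambda_c)=0$, and $0\leq1-\lambda_c\leq L_0^{-1.23}$ by (\ref{final}). By Lemma \ref{monotone},
\[
\kappa(\lambda)=(1+o(1))(\lambda_c-\lambda)\quad\mbox{for all}\ \lambda\in\Lambda .
\]
Hence every $\lambda<\lambda_c$ in $\Lambda$ has an analytic foliation with $h'>0$, and $\Lambda$ is a neighborhood of $\lambda$ in $[0,\infty)$. So $\Lambda\cap[0,\lambda_c)$ is open and closed in $[0,\lambda_c)$, and therefore $\Lambda=[0,\lambda_c]$.

Put $\varepsilon_c=1/\lambda_c$. Parts 1), 2) and 3) now follow from Lemmas \ref{unique} and \ref{closed}. The inequality in 4) is (\ref{final}). Finally, (\ref{hull}) implies for $r>0$ that
\[
2\big(h(\theta+r)-h(\theta)\big)\geq J(z)\big(h(\theta+z\cdot\omega+r)-h(\theta+z\cdot\omega)\big).
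\]
At $\lambda_c$, the cube root growth of $h$ at $0$ therefore spreads to the dense set $\Z^d\cdot\omega+2\pi\Z$.
\end{proof}

\appendix
\section{Two standard lemmas}\label{appendix}

\begin{proof}[Proof of Lemma \ref{arith}]
Part 1) follows from the Borel-Cantelli lemma, since $d\geq3$. For part 2), consider a box in $\Z^d$ with sides at most $a$. By the Erd\H{o}s-Tur\'an inequality \cite{KN}, the number of its points $z$ for which $z\cdot\omega$ lies in a given arc differs from the expected number by at most
\[
C+C\sum_{k=1}^{a^d}\frac1k\prod_{j=1}^d\min\big(a,\langle k\omega_j\rangle^{-1}\big).
\]
The mean of this expression over $\omega$ is at most $C(1+\log a)^{d+1}$. By Borel-Cantelli along $a=2^j$, it is at most $Ca$ for almost every $\omega$. Koksma's inequality \cite{KN} then gives the claim when $w$ is the indicator function of a box. A general $w$ is a superposition of such indicator functions, with total weight $\max w$.
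\end{proof}

\begin{proof}[Proof of Lemma \ref{kam}]
We follow the scheme of Moser \cite{Mo}. In this proof, constants may depend on $R$ and $h$, and $\|\cdot\|_\eta$ is the supremum norm on $|\im\theta|<\eta$. For $\nu$ near $\lambda$, put $\mathcal E(g)=g-Jg-\nu\sin g$. Let $g-\mathrm{id}$ be periodic and holomorphic on this strip, with $g'$ uniformly close to $h'(\re\theta)$. Writing $w_z=w(\cdot+z\cdot\omega)$, we have
\[
g'\,D\mathcal E(g)[g'w]=\mathcal Lw+g'\,\mathcal E(g)'\,w,\qquad\mathcal Lw=\sum_zJ(z)\,g'g'_z\,(w-w_z).
\]
Moreover, $g'\mathcal E(g)$ has mean zero.

Since $\re(g'g'_z)\geq c$, on every horizontal line the form of $\mathcal L$ is bounded and coercive for the energy $\sum_k(1-\hat J(k\omega))|\hat w_k|^2$. By Lemma \ref{arith}, $1-\hat J(k\omega)\geq c/|k|$ for $k\neq0$. The Lax-Milgram theorem thus solves $\mathcal Lw=-g'\mathcal E(g)$ on every line, as a bounded map from $H^{1/2}$ to $H^{-1/2}$. The solution of mean zero depends holomorphically on complex translations of the coefficients, so it defines a holomorphic function. Summing its Fourier series gives $\|w\|_{\eta'}\leq C(\eta-\eta')^{-2}\|\mathcal E(g)\|_\eta$ for $\eta'<\eta$. Hence
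\[
\|\mathcal E(g+g'w)\|_{\eta'}\leq C(\eta-\eta')^{-4}\|\mathcal E(g)\|_\eta^2,\qquad\|(g'w)'\|_{\eta'}\leq C(\eta-\eta')^{-3}\|\mathcal E(g)\|_\eta .
\]
If $\|\mathcal E(g)\|_\eta\leq c\eta^5$, then this Newton iteration converges on the strip of half the width, to a real analytic and increasing solution.

We start from the Fourier truncation of $h-\mathrm{id}$ at frequency $1/\eta$. As $h\in C^{10}$ solves (\ref{hull}), the initial error is at most $C\eta^8+C|\nu-\lambda|$. We first choose $\eta$ small and then $\nu$ close to $\lambda$. This shows that $\nu\in\Lambda$ if $\nu\geq0$. For $\nu=\lambda$, the analytic solution is a translate of $h$ by Lemma \ref{unique}.
\end{proof}

\end{document}
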